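\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title[Gaseous stars beyond gravitational collapse]
{Global entropy solutions beyond gravitational collapse to 3D spherically
symmetric compressible Euler--Poisson equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study spherically symmetric inviscid gaseous stars with adiabatic exponent
$1<\gamma\le\frac43$, allowing the gas to fall into a point mass at the center.
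Global entropy solutions are constructed for large data of arbitrary total mass,
provided that the data are gravitationally trapped near the center. For
$\gamma<\frac43$ this covers every bounded, compactly supported star with an
arbitrarily small central point mass. For $\gamma<\frac65$ it also covers a dense
set of finite energy data without point mass, for which a point mass forms at
once. We prove bounds that are uniform in time, show that the flow near the center
becomes a supersonic inflow, and determine the long time behavior: all of the gas
is either absorbed or escapes to infinity.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

A barotropic gas moving in its own gravitational field in $\R^3$ obeys
\begin{equation}\label{full}
\left\{\begin{aligned}
&\rho_t+\dv(\rho\bu)=0,\\
&(\rho\bu)_t+\dv(\rho\bu\otimes\bu)+\nabla p
 =\mu\Delta\bu+(\lambda+\mu)\nabla\dv\bu+\rho\nabla\Phi,\\
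&-\Delta\Phi=\rho ,
\end{aligned}\right.
\end{equation}
where $\rho$ is the density, $\bu$ the velocity, $p$ the pressure and $\Phi$ the
potential. This is the Navier--Stokes--Poisson system when $\mu>0$, and the
Euler--Poisson system when $\mu=\lambda=0$. We take a polytropic pressure and
choose units so that
\[
p=\frac{\theta^2}{\gamma}\rho^\gamma,\qquad \theta=\frac{\gamma-1}{2},\qquad\gamma>1 .
\]
If a star is shrunk by a factor $L$, its internal energy is multiplied by
$L^{3(\gamma-1)}$ and its gravitational energy by $L$. Hence for
$\gamma\le\frac43$ the conserved energy does not prevent collapse. The Lane--Emden
equilibria are unstable for $\frac65<\gamma<\frac43$, and for $\gamma<\frac65$
there is no equilibrium of finite mass; see \cite{Chandra,Lin}.

The general existence theorems for $\gamma\le\frac43$ impose conditions that rule
out collapse. For the viscous free boundary problem with
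$\frac65<\gamma\le\frac43$, Kong and Li \cite{KL} obtained global spherically
symmetric weak solutions below a critical mass and showed that the star expands.
Cao \cite{Cao} enlarged their set of data up to the threshold given by the
Lane--Emden stars. For the inviscid system the corresponding results are due to
Chen, He, Wang and Yuan \cite{CHWY}; see also \cite{CHLWW,CCL}. In all these works
the gravitational energy is dominated by the internal energy. The range
$\gamma\le\frac65$ is left open in \cite{CHWY}, where it is also asked whether a
delta measure forms when the mass condition fails. Collapse is known for special
families of solutions. Examples are the homologous stars of \cite{GW}, the
self-similar solutions of \cite{GHJS}, and the nearly pressureless solutions of
Guo, Had\v{z}i\'c and Jang \cite{GHJ}, which continue to fall into the center
after the first singularity; see \cite{ChenLin} for white dwarfs. As far as we
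know, there has been no existence theory for general large data, with shocks and
vacuum, in the presence of collapse. The obstacle is that gas falling into a point
releases an infinite amount of energy, and one has to show that this energy does
not come back.

In this paper we give such a theory for the Euler--Poisson system with
$1<\gamma\le\frac43$. We assume that the data are trapped near the center, in the
sense of \eqref{trap} below. There is no restriction on the total mass, and away
from the center the data are arbitrary bounded functions of compact support. The
solutions describe the accretion onto a point mass studied by Bondi \cite{Bondi}
and the inside-out collapse studied by Shu \cite{Shu}, without any assumption of
stationarity or self-similarity.

Let $\mu=\lambda=0$, $r=|\mathbf x|$, $\rho=\rho(r,t)$ and
$\bu=u(r,t)\mathbf x/r$. Masses are measured per unit solid angle. The initial
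data consist of a point mass $m_*(0)\ge0$ and a gas $(\rho_0,u_0)$, with
\[
m_0(r)=m_*(0)+\int_0^r\rho_0s^2\dd s,\qquad M=m_0(\infty)<\infty .
\]
The mass inside the radius $r$ and the point mass at time $t$ are
\begin{equation}\label{mass}
m(r,t)=M-\int_r^\infty\rho s^2\dd s,\qquad m_*(t)=\lim_{r\to0}m(r,t).
\end{equation}
For $r>0$, system \eqref{full} becomes
\begin{equation}\label{EP}
\rho_t+(\rho u)_r=\rho f,\qquad (\rho u)_t+(\rho u^2+p)_r=\rho(fu+g),
\end{equation}
where
\begin{equation}\label{fg}
f=-\frac{2u}{r},\qquad g=-\frac{m}{r^2}.
\end{equation}
Put $c=\rho^\theta$. The Riemann invariants and the characteristic speeds are
\[
w=u+c,\qquad z=u-c,\qquad \lambda_\pm=u\pm\theta c .
\]
We set $u=0$ where $\rho=0$, and say that a property holds \emph{on the gas} if it
holds almost everywhere on $\{\rho>0\}$.

Let $\omega$ be the probability measure on $[-1,1]$ with density proportional to
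$(1-s^2)^{\frac{3-\gamma}{2(\gamma-1)}}$. For $\psi\in C^2(\R)$ define
\begin{gather*}
\eta^\psi=\rho\int\psi(u+cs)\dd\omega,\qquad
q^\psi=\rho\int(u+\theta cs)\,\psi(u+cs)\dd\omega,\\
S^\psi=\rho\int\big[f\psi(u+cs)+(\theta csf+g)\,\psi'(u+cs)\big]\dd\omega .
\end{gather*}
The pairs $(\eta^\psi,q^\psi)$ are the weak entropy pairs of isentropic gas
dynamics, and $\eta^\psi$ is convex in $(\rho,\rho u)$ when $\psi$ is convex
\cite{LPT}.

\begin{definition}\label{def}
A pair $(\rho,u)$ is a global entropy solution of \eqref{mass}--\eqref{fg} if
$\rho\ge0$ and $u$ are locally bounded on $(0,\infty)\times[0,\infty)$, the support
of $\rho$ is bounded on bounded time intervals, $m\ge0$, and
\begin{equation}\label{ent}
\iint\big(\eta^\psi\varphi_t+q^\psi\varphi_r+S^\psi\varphi\big)\dd r\dd t
+\int\eta^\psi(\rho_0,u_0)\,\varphi(r,0)\dd r\ge0
\end{equation}
for every convex $\psi\in C^2(\R)$ and every Lipschitz $\varphi\ge0$ with compact
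support in $(0,\infty)\times[0,\infty)$.
\end{definition}

The choices $\psi=\pm1$ and $\psi(s)=\pm s$ give \eqref{EP} together with the
initial conditions. We fix the constants
\begin{equation}\label{const}
\nu=\frac{\gamma-1}{2-\gamma}\in\Big(0,\frac12\Big],\qquad
J_*=2\Big(\frac{200}{\theta}\Big)^{\nu/2},\qquad \beta=\frac1{40},
\end{equation}
which have not been optimized. Note that $1-2\nu=\frac{4-3\gamma}{2-\gamma}$ and
$\frac1\theta-2=\frac2\nu$.

\begin{theorem}[Global existence]\label{thm1}
Let $1<\gamma\le\frac43$ and $0<M<\infty$. Assume that $\rho_0=0$ for $r>a_0$ and
that $|u_0|+\rho_0^\theta\le C_0r^{-1/2}$. Assume also that, for some $r_1>0$ and
all $0<r\le r_1$,
\begin{equation}\label{trap}
m_0(r)\ge 64J_*^2\,r^{\frac{4-3\gamma}{2-\gamma}},\qquad
u_0+\rho_0^\theta\le\frac1{80}\sqrt{\frac{m_0(r)}{r}} .
\end{equation}
Then there is a global entropy solution with the following properties.

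\noindent{\rm(i) (Uniform bounds)} For a constant $C$ independent of time,
\begin{equation}\label{bound}
|u|+\rho^\theta\le C\big(1+r^{-1/2}\big)\quad\text{a.e.},\qquad
\rho=0\ \text{ for }r>a_0+Ct .
\end{equation}

\noindent{\rm(ii) (Point mass)} The function $m_*$ is nondecreasing on
$[0,\infty)$ and continuous at $t=0$. If $\gamma<\frac43$, there is
$\kappa_\gamma>0$, depending only on $\gamma$, such that
\begin{equation}\label{rate}
m_*(t)\ge\min\{m_0(r_1),\ \kappa_\gamma t^{4-3\gamma}\}\qquad\text{for all }t>0 .
\end{equation}

\noindent{\rm(iii) (Supersonic inflow)} For every $t_0>0$ there are
$r_2,\sigma_0>0$ such that
\begin{equation}\label{horizon}
u+\rho^\theta\le-\sigma_0r^{-1/2}\qquad\text{on the gas in }\{r\le r_2,\ t\ge t_0\}.
\end{equation}
For $t>0$, the mass equation holds in all of $\R^3$ for the measure
$\rho\dd\mathbf x+4\pi m_*(t)\delta_0$. The momentum equation holds for all smooth
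radial test fields, including those whose support contains the origin.
\end{theorem}

By (ii), the limit $m_\infty=\lim_{t\to\infty}m_*(t)$ exists and lies in $(0,M]$.

\begin{theorem}[Long time behavior]\label{thm2}
The solution of Theorem \ref{thm1} satisfies
\begin{equation}\label{final}
\lim_{t\to\infty}m(R,t)=m_\infty\qquad\text{for every }R>0 .
\end{equation}
Thus the mass $m_\infty$ is absorbed and the remaining mass $M-m_\infty$ escapes to
infinity. Both $m_\infty=M$ and $m_\infty<M$ occur:

\noindent{\rm(a)} If $\gamma<\frac43$ and \eqref{trap} holds with $r_1=a_0$, then
the whole star is absorbed by the time $(M/\kappa_\gamma)^{1/(4-3\gamma)}$.

\noindent{\rm(b)} If $u_0-\rho_0^\theta\ge\sqrt{2M/r}$ on the gas in $\{r>r_4\}$
for some $r_4>0$, then $m_\infty\le m_0(r_4)$.
\end{theorem}

\begin{remark}
Condition \eqref{trap} concerns an arbitrarily small neighborhood of the center.
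Let $(\tilde\rho_0,u_0)$ be any bounded data of compact support.

(1) Let $\rho_0=\tilde\rho_0$. If $\gamma<\frac43$, then \eqref{trap} holds for
every $m_*(0)>0$, however small. If $\gamma=\frac43$, it holds when
$m_*(0)\ge64J_*^2$.

(2) Let $\gamma<\frac43$, $m_*(0)=0$ and
$\rho_0=\tilde\rho_0+\epsilon r^{-\alpha}\mathbf 1_{\{r<1\}}$, where $\epsilon>0$ and
$\frac2{2-\gamma}<\alpha<3$. Near the center $m_0\sim r^{3-\alpha}$ and
$\rho_0^\theta\sim r^{-\alpha\theta}=o(\sqrt{m_0/r})$, so \eqref{trap} holds. By
\eqref{rate}, a point mass is present at every positive time.

(3) If $\gamma<\frac65$, we can take $\alpha<\frac52$ in (2). The added density is
then of size $O(\epsilon)$ in $L^1\cap L^{6/5}(\R^3)$, and the kinetic, internal
and gravitational energies are finite. Hence global solutions that form a delta
measure immediately exist for a set of data that is dense for
$(\rho_0,\sqrt{\rho_0}u_0)\in(L^1\cap L^{6/5})\times L^2$.
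\end{remark}

\begin{remark}
The theorems do not cover data with bounded density and no point mass, and they do
not assert uniqueness. Nor do they cover the viscous system of \cite{KL}, because
the proof uses all the convex entropies $\eta^\psi$.
\end{remark}

The proof makes no use of the total energy. Invariant regions depending on the
radius have been used for spherically symmetric Euler flows by Chen \cite{Chen97},
Tsuge \cite{Tsuge06}, and Huang, Li and Yuan \cite{HLY}. Tsuge \cite{Tsuge23} has
also used nonlocal corrections of the Riemann invariants. Our barriers depend on
the enclosed mass $m$. An outgoing sound wave in converging gas is amplified at the
rate $2\theta c|u|/r$, and it is slowed by gravity at the rate $m/r^2$. If the gas
is cold, gravity wins. If the gas is hot, it is very dense, so the wave crosses
mass quickly and a barrier that increases with $m$ stays ahead of it. The two cases
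cover all states when the Jeans number $J=\sqrt{m/r}\,r^\nu$ is large, which is the
meaning of \eqref{trap}.

Section \ref{sec2} introduces an approximate problem, proves a comparison principle
for entropy solutions, constructs the barriers and proves Theorem \ref{thm1}.
Section \ref{sec3} contains the proof of Theorem \ref{thm2}.

\section{A-Priori Estimates}\label{sec2}

We approximate the problem by replacing the ball $\{r<\delta\}$ with a pipe of
constant cross section, through which gravity drains the gas to $r=-\infty$. For
$0<\delta<r_1$ put $\hat r=\max\{r,\delta\}$ and $m_\delta=m_0(\delta)>0$. We solve
\eqref{EP} for $r\in\R$, with
\begin{equation}\label{approx}
f=-\frac{2u}{r}\mathbf 1_{\{r>\delta\}},\qquad g=-\frac m{\hat r^2},\qquad
m=m_\delta+\int_{-\infty}^r\rho\hat r^2\dd r ,
\end{equation}
and with the data $(\rho_0,u_0)\mathbf 1_{\{r>\delta\}}$. Entropy solutions are
defined by \eqref{ent}, now with test functions on $\R\times[0,T)$. They conserve
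$\int\rho\hat r^2\dd r$. Hence $m_\delta\le m\le M$, and for $r>\delta$ the
equations are exactly \eqref{mass}--\eqref{fg}. We omit the index $\delta$ on
solutions. For the original problem we put $\hat r=r$.

In both problems $m$ is locally Lipschitz, and
\begin{equation}\label{mt}
m_r=\rho\hat r^2,\qquad m_t+um_r=0 .
\end{equation}
Write $\dd m=\rho\hat r^2\dd r$. If $F(m,r,t)$ is Lipschitz and piecewise $C^1$, and
vanishes near $r=0$ in the original problem, then
\begin{equation}\label{transport}
\frac{\mathrm d}{\mathrm dt}\int F\dd m=\int(F_t+uF_r)\dd m .
\end{equation}
Here and below, subscripts on a function of $(m,r,t)$ denote partial derivatives
with respect to these three variables. Throughout,
\[
V=\sqrt{m/\hat r},\qquad J=V\hat r^{\,\nu}=V^{1-2\nu}m^\nu .
\]

We use the compactness theorem of DiPerna \cite{DiPerna}, Ding, Chen and Luo
\cite{DCL}, and Lions, Perthame and Souganidis \cite{LPS}.

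\begin{theorem}[\cite{DiPerna,DCL,LPS}]\label{CC}
Let $(\rho_n,u_n)$, with $\rho_n\ge0$, be bounded in $L^\infty$ on an open subset
of $\R^2$. Suppose that
$\partial_t\eta^\psi(\rho_n,u_n)+\partial_rq^\psi(\rho_n,u_n)$ is relatively compact
in $H^{-1}_{\rm loc}$ for every $\psi\in C^2(\R)$. Then a subsequence of
$(\rho_n,\rho_nu_n)$ converges almost everywhere.
\end{theorem}

\begin{lemma}[Local existence]\label{local}
For compactly supported data with total mass $M$ and $|u|+c\le S$, problem
\eqref{EP}, \eqref{approx} has a bounded, compactly supported entropy solution on
an interval $[0,\tau]$, where $\tau=\tau(S,\delta,M)>0$. The solution can be
continued as long as $|u|+c$ stays bounded.
\end{lemma}

\begin{proof}
This is the standard vanishing viscosity construction. Add
$\epsilon\partial_r^2(\rho,\rho u)$ to the right side of \eqref{EP}, mollify the
data and the coefficients, and add $\epsilon$ to the initial density. In $f$,
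truncate $u$ at the level $N=2S+1$. Fix an interval $[-L,L]$ that contains the
support of the data well inside it. In $g$, replace $m$ by
$\min\{M,m_\delta+\int_{-L}^r\rho\hat r^2\dd r\}$. Finally, cut off $f$ and $g$ near
$r=\pm L$.

Then $|f|\le2N/\delta$ and $|g|\le M/\delta^2$. The sources in the equations for
$w$ and $z$ are $g\pm\theta cf$. The maximum principle therefore gives $|u|+c\le N$
on an interval $[0,\tau]$ with $\tau=\tau(S,\delta,M)$. The bounded terms $f$ and
$g$ do not affect the usual positivity and entropy estimates \cite{DiPerna,LPS}, so
Theorem \ref{CC} applies as $\epsilon\to0$. The nonlocal term converges along with
$\rho$, and the limit satisfies \eqref{ent}. In the limit $|u|\le N$, so the support
spreads with speed at most $N$ and the mass is conserved. Hence all the truncations
are inactive.

The functions $\rho$ and $\rho u$ are weakly continuous in time, and convex
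entropies are weakly lower semicontinuous. Therefore entropy solutions on adjacent
time intervals can be glued together, which proves the last assertion.
\end{proof}

\subsection{A comparison principle}
For a function $k(m,r,t)$ define
\begin{equation}\label{L}
\cL^\pm k=g\pm\theta cf-k_t-\lambda_\pm k_r\mp\theta c\rho\hat r^2k_m .
\end{equation}
For a smooth solution, $\cL^+k=(\partial_t+\lambda_+\partial_r)(w-k)$ and
$\cL^-k=(\partial_t+\lambda_-\partial_r)(z-k)$. The next lemma shows that the
resulting maximum principle holds for entropy solutions. It rests on the kinetic
form of the entropies in \cite{LPT}.

\begin{lemma}\label{comp}
Let $(\rho,u)$ be an entropy solution of the approximate or the original problem on
$[0,T]$, and let $I$ be an open interval of the $r$-domain. Let $k(m,r,t)$ be
locally Lipschitz and piecewise $C^1$, and let $\phi(m)\ge0$ be Lipschitz and
nonincreasing. Set
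\[
G=\{(r,t)\in I\times(0,T):\ \rho>0,\ \phi(m)>0,\ w>k\}.
\]
Assume that, up to a null set, $G$ lies over a compact subset of $I$. Assume that
initially $w\le k$ on the gas in $I\cap\{\phi(m)>0\}$, and that
\begin{equation}\label{super}
\cL^+k\le C(w-k)\quad\text{a.e. on }G .
\end{equation}
Then $G$ is a null set.

The same holds for lower barriers. In that case $\phi$ is nondecreasing, $G$ is
defined by $z<k$, the initial condition is $z\ge k$, and \eqref{super} is replaced
by $\cL^-k\ge-C(k-z)$.
\end{lemma}

\begin{proof}
Let $\psi(y)=y_+^3$, and let $j_h\ge0$ be a mollifier on $\R$. Apply \eqref{ent} to
$\psi(\cdot-\kappa)$ with the test function $\varphi\,j_h(k-\kappa)$, integrate over
$\kappa\in\R$, and let $h\to0$. Write
\[
\xi=u+cs-k,\qquad D_s=\partial_t+(u+\theta cs)\partial_r ,
\]
where $D_s$ acts on $k(m(r,t),r,t)$ as a function of $(r,t)$. We obtain
\begin{equation}\label{varent}
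\iint\rho\int\Big[\psi(\xi)\,(D_s\varphi+f\varphi)
+\varphi\,\psi'(\xi)\,(g+\theta csf-D_sk)\Big]\dd\omega\dd r\dd t\ge0,
\end{equation}
provided that the initial term vanishes. Choose $\varphi=\chi(t)\zeta(r)\phi(m)$.
Here $\chi\ge0$ vanishes near $T$, and $0\le\zeta\in C_c^1(I)$ equals $1$ near the
projection of $G$. The initial term then vanishes by assumption, and the integrand
vanishes outside $G$.

By \eqref{mt}, $D_s\phi(m)=\theta cs\rho\hat r^2\phi'(m)$. Since $\psi$ is
nondecreasing and $\omega$ is even, $\int s\,\psi(\xi)\dd\omega\ge0$. Hence this
term contributes a nonpositive amount to \eqref{varent}.

On $G$ put $y=w-k>0$, so that $\xi=y-c(1-s)$. Where $\psi'(\xi)\ne0$ we have
$c(1-s)<y$. At such points \eqref{mt} and \eqref{super} give
\[
g+\theta csf-D_sk=\cL^+k-\theta c(1-s)\big(f-k_r-\rho\hat r^2k_m\big)\le Cy .
\]
The measure $\omega$ satisfies $\omega\{1-s\le h\}\le C\omega\{1-s\le h/2\}$ for all
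$h>0$. Therefore
\[
y\int\psi'(\xi)\dd\omega\le3y^3\,\omega\{c(1-s)\le y\}
\le Cy^3\,\omega\{c(1-s)\le y/2\}\le C\int\psi(\xi)\dd\omega .
\]
Let $\mathcal N(t)=\int\zeta\phi(m)\rho\int\psi(\xi)\dd\omega\dd r$. We have shown
that $\int(\chi'+C\chi)\mathcal N\dd t\ge0$ for all admissible $\chi$. Hence
$\mathcal N=0$ almost everywhere, and $G$ is null. The statement for $z$ follows by
the reflection $(r,u,m)\mapsto(-r,-u,-m)$.
\end{proof}

For fixed $(\rho,m,r,t)$, the expressions $\cL^\pm k$ are affine in $u$, with
locally bounded coefficients. Hence \eqref{super} holds if $\cL^+k\le0$ when $u$ is
replaced by $k-c$. The analogous statement holds for $\cL^-k$ and $u=k+c$. The next
lemma is the basic computation.

\begin{lemma}\label{crit}
Suppose that at a point where $\hat r=r$ we have
\begin{equation}\label{critcond}
|k|+r|k_r|\le\frac V4,\qquad k_t\ge-\frac{V^2}{4r},\qquad k_m\ge\sigma\frac Vm,
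\qquad \sigma J^{2/\nu}\ge\frac\beta2J_*^{2/\nu}.
\end{equation}
Then $\cL^+k\le0$ at this point for every $c\ge0$ and $u=k-c$.
\end{lemma}

\begin{proof}
Both $|u|$ and $|\lambda_+|$ are at most $c+V/4$. Since $m=rV^2$ and
$2\theta\le\frac13$,
\[
r\,\cL^+k\le\Big(\frac c3+\frac V4\Big)\Big(c+\frac V4\Big)-\frac34V^2
-\sigma\theta\,\frac cV\,\rho r^2 .
\]
If $c\le V/2$, the first term is at most $\frac5{16}V^2$, and the right side is
negative. If $c\ge V/2$, the first term is at most $\frac54c^2$. In this case
$\rho r^2=c^2(cr^\nu)^{2/\nu}\ge c^2(J/2)^{2/\nu}$. By \eqref{const},
\[
\sigma\theta\,\frac cV\,\rho r^2\ge\frac{\beta\theta}4\Big(\frac{J_*}2\Big)^{2/\nu}c^2
=\frac54c^2 . \qedhere
\]
\end{proof}

\subsection{Bounds on the Riemann invariants}
In this subsection $(\rho,u)$ is a bounded, compactly supported entropy solution of
the approximate problem on $[0,T]$, and the data satisfy the assumptions of Theorem
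\ref{thm1}. Put $m_1=m_0(r_1)$. We first show that the trapped gas stays trapped
and falls in.

\begin{lemma}\label{lemtrap}
We have $J\ge J_*$ on the gas in $\{\delta<r\le r_1\}$. If $\gamma<\frac43$, there
are $\kappa_\gamma>0$ and radii $r_\delta$, with $r_\delta\to0$ as $\delta\to0$,
such that
\begin{equation}\label{absorb}
m(r,t)\ge\min\{m_1,\kappa_\gamma t^{4-3\gamma}\}\qquad\text{for }r\ge r_\delta .
\end{equation}
\end{lemma}

\begin{proof}
If $\gamma=\frac43$, then $J^2=m\ge m_\delta\ge64J_*^2$ and there is nothing to
prove. Let $\gamma<\frac43$. At points with $m\ge m_1$ and $\delta<r\le r_1$,
condition \eqref{trap} gives $J^2\ge m_1r_1^{2\nu-1}\ge64J_*^2$. It remains to study
the gas with $m<m_1$.

Define
\[
Y_0(m)=2\big(J_*m^{-\nu}\big)^{\frac1{1-2\nu}},\qquad
V_\delta=\frac14\sqrt{m_\delta/\delta}.
\]
Then $J\ge J_*$ is equivalent to $V\ge Y_0(m)/2$. By \eqref{trap}, initially
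$V\ge4Y_0(m)$ for $\delta\le r\le r_1$. In particular
$V_\delta\ge Y_0(m_\delta)\ge Y_0(m)$ for all $m\ge m_\delta$. Also
$V_\delta\ge2J_*\delta^{-\nu}\to\infty$ as $\delta\to0$. Set
\[
Y(m,t)=\Big(\max\Big\{Y_0(m)^{-3}-\frac{3\beta t}{2m},\ V_\delta^{-3}\Big\}\Big)^{-1/3},
\qquad R(m,t)=\frac m{Y^2}.
\]
These functions satisfy
\begin{equation}\label{Y}
Y(m,0)=Y_0(m),\quad Y_m\le0,\quad 0\le Y_t\le\frac{\beta Y^4}{2m},\quad
-\beta Y\le R_t\le0,\quad R\ge16\delta .
\end{equation}
We claim that
\begin{equation}\label{inside}
r\le R(m,t)\qquad\text{on the gas in }\{m<m_1\}.
\end{equation}
This holds at $t=0$. Suppose that it holds up to a time $T'$. The functions $u$ and
$R_t$ are bounded, and $R\ge16\delta$. Apply \eqref{transport} with
\[
F=(m_1-m)_+\big(r-R(m,T')-\|u\|_\infty(t-T')\big)_+ .
\]
It shows that $r\le4R$, and so $V\ge Y/2$, on the gas in $\{m<m_1\}$ up to the time
$T'+\tau$, where $\tau>0$ is independent of $T'$.

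On $[0,T'+\tau]$ we apply Lemma \ref{comp} with $I=\R$, $\phi=(m_1-m)_+$ and
\[
k=\beta(V-2Y).
\]
Initially $w\le\beta V/2\le k$ on the gas in $\{m<m_1\}$. From $V\ge Y/2$ and
\eqref{Y} we get $J\ge J_*$ and
\[
|k|+\hat r|k_r|\le\frac72\beta V,\qquad
k_t\ge-\frac{\beta^2Y^4}{m}\ge-\frac{16\beta^2V^2}{\hat r},\qquad
k_m\ge\frac{\beta V}{2m}.
\]
For $r>\delta$ these inequalities imply \eqref{critcond} with $\sigma=\beta/2$. For
$r<\delta$ we have $f=k_r=0$, so $\cL^+k\le-V^2/\delta-k_t\le0$. Hence $w\le k$ on
the gas in $\{m<m_1\}$.

Where in addition $r>R$, we have $V<Y$ and therefore
$u\le w\le-\beta Y\le R_t$. Now \eqref{transport} with $F=(m_1-m)_+(r-R)_+$ gives
\eqref{inside} up to the time $T'+\tau$. Finitely many such steps prove the claim.

By \eqref{inside}, $V\ge Y\ge Y_0$ on the gas in $\{m<m_1\}$, so $J\ge J_*$ there.
Finally, $Y=V_\delta$ as soon as $\frac32\beta t\ge mY_0(m)^{-3}$. Since
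$\frac{1+\nu}{1-2\nu}=\frac1{4-3\gamma}$, this condition has the form
$m\le\kappa_\gamma t^{4-3\gamma}$. Thus all the gas with
$m<\min\{m_1,\kappa_\gamma t^{4-3\gamma}\}$ lies in $r\le r_\delta:=M/V_\delta^2$.
This proves \eqref{absorb}.
\end{proof}

The next estimate says that the energy released near the center does not come back.

\begin{lemma}\label{lemw}
Let $K=\max\{J_*r_1^{-\nu},\,C_0r_1^{-1/2}\}$. Then, on the gas,
\begin{equation}\label{wbound}
w\le\sqrt{K^2+\beta^2V^2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $k$ be the right side of \eqref{wbound}. We apply Lemma \ref{comp} with $I=\R$
and $\phi=1$. The bound holds initially. For $r<\delta$ we have $\cL^+k\le0$,
because $f=k_r=k_t=0$ and $k_m>0$. For $r>\delta$,
\[
k_r=-\frac{\beta^2V^2}{2rk},\qquad k_m=\frac{\beta^2}{2rk}.
\]
If $u=k-c$, then $\lambda_+\le k$, and so
\[
r\,\cL^+k\le2\theta c(c-k)-\frac12V^2-\frac{\beta^2\theta}2\,\frac ck\,\rho r^2 .
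\]
The right side is negative if $c\le k$ or $c\le V$. Suppose that $c>\max\{k,V\}$.
Then $cr^\nu\ge J_*$. This follows from Lemma \ref{lemtrap} when $r\le r_1$, and
from $k\ge K$ when $r\ge r_1$. By \eqref{const}, $\beta^2J_*^{2/\nu}\ge12$. Hence
\[
\frac{\beta^2\theta}2\,\frac ck\,\rho r^2\ge\frac{\beta^2\theta}2J_*^{2/\nu}c^2
\ge2\theta c^2 ,
\]
and again $\cL^+k\le0$.
\end{proof}

\begin{lemma}\label{lemz}
Let $y(r)=1+r^{-3\theta}+r^{-1/2}$ for $r\ge\delta$, and let
$y(r)=y(\delta)+y'(\delta)(r-\delta)$ for $r<\delta$. There is a constant $C_1$,
independent of $\delta$ and $T$, such that on the gas
\begin{equation}\label{zbound}
z\ge-Z,\qquad Z=C_1(2M-m)\,y(r).
\end{equation}
\end{lemma}

\begin{proof}
Take $C_1$ so large that \eqref{zbound} holds initially and that $Z$ exceeds the
right side of \eqref{wbound}. On the set $\{z<-Z\}$ we then have
\[
u=\tfrac12(w+z)<0,\qquad |z|=|u|+c,\qquad -\lambda_-\ge\theta|z| .
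\]
Since $Z_r<0$ and $-Z_m\ge Z/(2M)$, it follows that
\[
\cL^-(-Z)\ge\theta|z||Z_r|+\frac{\theta c\rho\hat r^2Z}{2M}-\frac M{\hat r^2}
-\frac{2\theta c|u|}{r}\mathbf 1_{\{r>\delta\}} .
\]
Half of the first term controls gravity. Indeed, for large $C_1$,
\[
\tfrac12\theta|z||Z_r|\ge\tfrac14\theta C_1^2M^2\hat r^{-2}\ge M\hat r^{-2}.
\]
It remains to control the last term, so let $r>\delta$. If $\rho r^3\le4M$, then for
large $C_1$
\[
\frac{2\theta c|u|}r\le2\theta(4M)^\theta r^{-1-3\theta}|z|\le\frac12\theta|z||Z_r| .
\]
If $\rho r^3>4M$, then $|u|\le Z+|z+Z|$ gives
\[
\frac{2\theta c|u|}r\le\frac{\theta c\rho r^2Z}{2M}+\frac{2\theta c}r|z+Z| .
\]
Thus $\cL^-(-Z)\ge-C|z+Z|$ on $\{z<-Z\}$, and Lemma \ref{comp} applies with
$\phi=1$.
\end{proof}

\subsection{The proof of Theorem \ref{thm1}}

\emph{Step 1. Existence and uniform bounds.}
Since $|u|+c=\max\{w,-z\}$, Lemmas \ref{lemw} and \ref{lemz} give
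\[
|u|+c\le C(1+r^{-1/2})\quad\text{for }r\ge\delta,\qquad
|u|+c\le C_\delta(1+|r|)\quad\text{for }r<\delta ,
\]
with $C$ independent of $\delta$ and $T$. The support therefore lies in
$r\le a_0+Ct$, and its left end moves at most exponentially fast. Hence $|u|+c$ is
bounded on bounded time intervals. By Lemma \ref{local}, the approximate solution
exists for all time.

On compact subsets of $(0,\infty)\times[0,\infty)$, the approximate solutions and
the sources $S^\psi$ are bounded uniformly in $\delta$. On bounded intervals, every
$\psi\in C^2$ is the difference of two convex $C^2$ functions. So by \eqref{ent},
the distributions $\partial_t\eta^\psi+\partial_rq^\psi$ are locally bounded as
measures. They are also locally bounded in $W^{-1,\infty}$, and hence relatively
compact in $H^{-1}_{\rm loc}$ by Murat's lemma \cite{Murat}.

By Theorem \ref{CC}, $(\rho,\rho u)$ converges almost everywhere along a sequence
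$\delta\to0$. The functions $m$ converge locally uniformly, by \eqref{mass},
\eqref{mt} and the bound on the support. We can pass to the limit in \eqref{ent},
and we obtain a global entropy solution that satisfies \eqref{bound}.

The limit also satisfies \eqref{wbound}, and $J\ge J_*$ on the gas in
$\{r\le r_1\}$. Inequality \eqref{absorb} gives \eqref{rate}. Since
$m_\delta\ge m_*(0)$, we have $m_*(t)\ge m_*(0)$. Moreover
$m_*(t)\le m(r,t)\to m_0(r)$ as $t\to0$, for every $r>0$. Hence $m_*$ is continuous
at $t=0$. From now on $(\rho,u)$ denotes this solution.

\smallskip
\emph{Step 2. Supersonic inflow.}
Fix $t_0>0$ and let $\underline m=\inf_{t\ge t_0/2}m_*(t)$. If $\gamma<\frac43$,
then $\underline m>0$ by \eqref{rate}. If $\gamma=\frac43$, then
$\underline m\ge64J_*^2$. Recall that $V\ge J_*r^{-\nu}$ on the gas in $\{r\le r_1\}$.
Using \eqref{wbound}, we can therefore choose $r_3\le r_1/2$ so small that
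$\underline m\,r_3^{2\nu-1}\ge J_*^2$ and
\begin{equation}\label{r3}
w\le2\beta V,\qquad \frac Vr\ge\frac{32\beta}{t_0}\qquad
\text{on the gas in }\{r\le2r_3\}.
\end{equation}

For small $\epsilon>0$ let $h(r,t)=\vartheta(t)\zeta(r)$, where the two factors are
piecewise smooth with values in $[0,1]$ and are chosen as follows. The function
$\vartheta$ vanishes for $t\le t_0/2$, equals $1$ for $t\ge t_0$, and satisfies
$0\le\vartheta'\le2/t_0$. The function $\zeta$ is supported in $[\epsilon,r_3]$,
equals $1$ on $[e\epsilon,r_3/e]$, and satisfies $|r\zeta'|\le1$. We apply Lemma
\ref{comp} with $I=(0,2r_3)$, $\phi=1$ and
\[
k=\frac\beta{\sqrt r}\Big(3(1-h)\sqrt m-h\,\frac{\underline m}{\sqrt m}\Big).
\]
The bound $w\le k$ holds initially by \eqref{trap}, and it holds on the gas in
$\{h=0\}$ by \eqref{r3}. Hence $G\subset\{h>0\}$ up to a null set. On this set
$m\ge\underline m$, and
\[
|k|+r|k_r|\le\frac{17}2\beta V\le\frac V4,\qquad
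k_t\ge-\frac{8\beta V}{t_0}\ge-\frac{V^2}{4r},\qquad
k_m\ge\frac{\beta\underline m}{2m}\,\frac Vm .
\]
With $\sigma=\beta\underline m/(2m)$, and since $1/\nu\ge2$, we also have
\[
\sigma J^{2/\nu}=\frac{\beta\underline m}{2m}\big(mr^{2\nu-1}\big)^{1/\nu}
\ge\frac\beta2\big(\underline m\,r^{2\nu-1}\big)^{1/\nu}\ge\frac\beta2J_*^{2/\nu}.
\]
Thus \eqref{critcond} holds, and $w\le k$ on the gas in $I$. Letting $\epsilon\to0$
gives \eqref{horizon} with $r_2=r_3/e$ and $\sigma_0=\beta\underline m/\sqrt M$.

\smallskip
\emph{Step 3. The equations at the origin.}
By \eqref{mt} and \eqref{horizon}, $m_t\ge\sigma_0\rho r^{3/2}$ for $r\le r_2$ and
$t\ge t_0$. Since $t_0$ is arbitrary, $m_*$ is nondecreasing. Integrating in time,
we also obtain
\begin{equation}\label{flux}
\int_{t_0}^\infty\rho r^2\dd t\le\frac M{\sigma_0}\,r^{1/2}\qquad
\text{for a.e. }r\le r_2 .
\end{equation}
By \eqref{bound}, near the center
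$\rho|u|+\rho u^2+p+\rho m/r\le C\rho/r$. By \eqref{flux}, this function is
integrable with respect to $r^2\dd r\dd t$ on $(0,r_2)\times(t_0,\infty)$.

The identity $m_t+\rho ur^2=0$ is now the mass equation in $\R^3$ for the measure
$\rho\dd\mathbf x+4\pi m_*\delta_0$. A smooth radial test field has the form
$\varphi(r,t)\mathbf x/r$ with $|\varphi|\le Cr$. It can be cut off near $r=0$ while
$|\varphi_r|+|\varphi|/r$ stays bounded. The momentum equation for this test field
follows by dominated convergence. This completes the proof of Theorem \ref{thm1}.
\qed

\section{Long Time Behavior}\label{sec3}

We show that no gas can remain at a finite distance from the center, or return
there infinitely often, without being absorbed. The reason is that the innermost
surviving layer has almost no pressure behind it, so that its mean radius is a
concave function of time.

\begin{proof}[The proof of Theorem \ref{thm2}]
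Take $t_0=1$ in \eqref{horizon}. By \eqref{flux}, the function
\[
m(r_2,t)-m_*(t)=\int_0^{r_2}\rho r^2\dd r
\]
is integrable on $(1,\infty)$. Both terms on the left are nondecreasing there.
Hence
\begin{equation}\label{empty}
m(r_2,t)\to m_\infty,\qquad \int_0^{r_2}\rho r^2\dd r\to0\qquad(t\to\infty).
\end{equation}

Since $m(R,t)\ge m_*(t)$, the failure of \eqref{final} would give $R>r_2$,
$\ell_0>0$ and times $t_n\to\infty$ with $m(R,t_n)\ge m_\infty+\ell_0$. Let
$0<\ell\le\ell_0$, to be chosen below, and put
\[
\phi(m)=\frac{(m_\infty+\ell-m)_+}{\ell}.
\]
Let $\zeta(r)$ be smooth, with $0\le\zeta\le1$, $\zeta=0$ for $r\le r_2/2$ and
$\zeta=1$ for $r\ge r_2$. Define
\[
N(t)=\frac2\ell\int\zeta\phi\dd m,\qquad
X(t)=\frac2\ell\int\zeta\phi\,r\dd m,\qquad
P(t)=\frac2\ell\int\zeta\phi\,u\dd m .
\]
Below, $o(1)$ refers to $t\to\infty$ with $\ell$ fixed. On the support of $\zeta$,
the functions $\rho$ and $u$ are bounded uniformly in time. So by \eqref{empty},
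every term that contains $\zeta'$ is $o(1)$. Using \eqref{empty} and
\eqref{transport}, we find that $P$ is bounded and that
\begin{equation}\label{X1}
N=1+o(1),\qquad X'=P+o(1),\qquad X\ge\frac{r_2}2N,\qquad X(t_n)\le RN(t_n).
\end{equation}

Testing the momentum equation with $\zeta(r)\phi(m)r^2$ gives
\[
P'=\frac2\ell\int\zeta\Big(\frac{2\phi\,p}{\rho r}+\phi'(m)\,r^2p
-\frac{\phi\,m}{r^2}\Big)\dd m+o(1).
\]
For large $t$ we have $m\ge m_*(t)\ge m_\infty-\ell$. The integral then extends over
a mass of at most $2\ell$, on which $\phi\le2$ and $\phi'=-1/\ell$. The sum of the
two pressure terms is nonpositive unless $\rho\le4\ell r^{-3}$. It is therefore at
most
\[
C\ell^{\gamma-1}r^{2-3\gamma}\le C_2\ell^{\gamma-1}\qquad\text{for }r\ge r_2/2,
\]
where $C_2$ is independent of $\ell$. For the gravity term, Jensen's inequality
gives $\frac2\ell\int\zeta\phi\,r^{-2}\dd m\ge N^3/X^2$. Consequently
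\begin{equation}\label{X2}
P'\le4C_2\ell^{\gamma-1}-\frac{m_*(t)N^3}{X^2}+o(1).
\end{equation}

By \eqref{X1}, a subsequence of the translates $X(t_n+\cdot)$ converges locally
uniformly to a Lipschitz function $\bar X:\R\to[r_2/2,\infty)$. By \eqref{X1} and
\eqref{X2},
\[
\bar X(0)\le R,\qquad
\bar X''\le4C_2\ell^{\gamma-1}-\frac{m_\infty}{\bar X^2}\quad\text{in }\mathcal D'(\R).
\]
Choose $\ell$ so small that $4C_2\ell^{\gamma-1}\le m_\infty/(8R^2)$. Then
$\bar X''\le-m_\infty/(8R^2)$ on the open set $\{\bar X<2R\}$. In particular
$\bar X$ is concave near $0$. After reversing time if necessary, we may assume that
$\bar X'(0+)\le0$. Then $\bar X$ stays below $R$ for $t>0$, and
\[
\bar X(t)\le R-\frac{m_\infty t^2}{16R^2}.
\]
This contradicts $\bar X\ge r_2/2$, and \eqref{final} is proved.

Assertion (a) is \eqref{rate} with $m_0(r_1)=M$.

To prove (b), put $m_2=m_0(r_4)$ and suppose that $m(r_4,t)\le m_2$ for $t\le T'$.
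This is true for $T'=0$. By \eqref{bound}, $|u|\le C_3$ for $r\ge r_4/2$. So by
\eqref{mt}, the set $\{m>m_2\}$ lies in $\{r>r_4/2\}$ up to the time
$T'+r_4/(2C_3)$. Up to this time we apply Lemma \ref{comp} with $I=(0,\infty)$,
$\phi=(m-m_2)_+$ and the lower barrier $k=\sqrt{2M/r}$. If $u=k+c$, then
$\lambda_-\ge k$, and
\[
\cL^-k=\frac{2\theta cu}r-\frac m{r^2}+\frac{\lambda_-k}{2r}\ge\frac{M-m}{r^2}\ge0 .
\]
Hence $u\ge z\ge k>0$ on the gas in $\{m>m_2\}$. By \eqref{mt}, $(m-m_2)_+$ is
nonincreasing in time. So $m(r_4,t)\le m_2$ up to the time $T'+r_4/(2C_3)$.
Repeating the argument gives $m(r_4,t)\le m_2$ for all $t$, and therefore
$m_\infty\le m_2$.
\end{proof}

\end{document}
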